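# The Partition Principle does not well-order the reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model of ZF in which the Partition Principle holds and the real line cannot be well-ordered. The model has no Vitali set and no Banach–Tarski paradox, so the Hahn–Banach theorem and the Boolean prime ideal theorem fail in it. Every set in the model is equipotent with $(\mathbb R\times\kappa)\sqcup\lambda$ for some ordinals $\kappa,\lambda$. Hence its cardinals are well-founded and have no infinite antichain.

## 1. Introduction

The Partition Principle (PP) says that if $S$ maps onto $T$, then $T$ injects into $S$. Pincus showed that PP implies $\mathsf{AC}_{\mathrm{WO}}$, choice for well-ordered families. Ryan-Smith [11] studies the fine structure of this implication, motivated by the problem of whether PP implies the axiom of choice.

That problem was solved negatively by OpenAI [9] in September 2026. Their model contains a non-well-orderable set $A$ of subsets of $\omega_1$, each of whose surjective images is well-orderable or equipotent with $A$. Its transitive version has no new countable sequences of ground-model elements. Its reals are therefore well-orderable, and the classical uses of choice on the real line remain available.

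This leaves open whether PP implies those uses of choice. It does imply dependent choice and that $\omega_1$ and $\mathbb R/\mathbb Q$ inject into $\mathbb R$. By a theorem of Sierpiński, it therefore gives a non-measurable set. We show that it does not give a Vitali set.

**Theorem A.** *If ZF is consistent, then so is ZF together with the following.*

1. $\mathsf{AC}_{\mathrm{WO}}$.
2. *Every set is equipotent with $(\mathbb R\times\kappa)\sqcup\lambda$ for some ordinals $\kappa,\lambda$. Moreover $|\mathbb R\times\omega_1|=|\mathbb R|$, and $\omega_2$ does not inject into $\mathbb R$.*
3. *Two Lebesgue measurable subsets of $\mathbb R^3$ have the same measure whenever they are equidecomposable by isometries, using countably many arbitrary pieces.*

**Corollary B.** *This theory proves the following.*

* (a) *PP holds. Also, if $|A_i|=|B_i|$ for all $i$ in an arbitrary set $I$, then $|\bigsqcup_i A_i|=|\bigsqcup_i B_i|$.*
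* (b) *There is no Banach–Tarski paradox, no Vitali set and no well-ordering of $\mathbb R$. The Hahn–Banach theorem and the Boolean prime ideal theorem fail.*
* (c) *Every nonempty class of cardinals has a minimal element, and every antichain of cardinals is finite.*

The sum principle in (a) is the strengthening of PP studied by Higasikawa [5]. Part (c) shows that well-foundedness of the cardinals does not imply choice, a problem discussed in [1, 2, 7] and still listed as open in [4]. It also answers the question of Feldman and Orhon [3] on infinite antichains. I have not seen these two answers recorded, but they can also be deduced from the properties of the set $A$ in [9]. The main new result is Theorem A, and with it the consistency of (a) with (b).

**Method and credit.** The overall plan has the same shape as that of [9]. One arranges that supports are closed under meets, that filters of supports are countably generated, and that each such filter is coded by new points. Our extension step is a relative of the "probe" and "merger" extensions of [9]. Earlier support arguments of this kind appear in [6], and the reduction of PP to a single set goes back to [12].

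In [9] the supports are organised by a monoid fixed in the ground model. Once reals are added, there are filters that the ground model cannot anticipate. We therefore replace the monoid by a random structure, built in $\omega_1$ steps, whose shape depends on its own earlier randomness. New points are attached directly to the objects that they must code, so no representatives are chosen. This preserves enough invariance of the measure to give (3).

**Conventions.** The ground model $V$ satisfies $V=L$, so $\diamondsuit$ and CH hold. In Sections 2–7, $\omega_1$ means $\omega_1^V$. Random variables take values in standard Borel spaces. We use disintegration of measures, Kolmogorov's extension theorem, and standard facts about forcing and ordinal definability [8].

## 2. Random structures

### Structures and types

Our languages consist of unary function symbols and unary predicates. A *term* is a finite, possibly empty, composite of function symbols. For a point $x$ of a structure, $\langle x\rangle$ is the substructure it generates, and $y\le x$ means $y\in\langle x\rangle$. The structure is *good* if $\le$ is antisymmetric and any two points have a meet:
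$$\langle x\rangle\cap\langle y\rangle=\langle x\wedge y\rangle .$$

The *type* $\bar x$ is the set of atomic formulas true of $x$. Points of the same type generate canonically isomorphic substructures. For a countable language the types form a compact metrizable space $Z$, on which terms act by $m\bar x=\overline{mx}$.

For $z\in Z$, let $A(z)$ be the structure generated by a point of type $z$, called its *root*. We also write $mz$ for the corresponding point of $A(z)$. For terms $a,a',k,l$, put
$$\Omega(a,a',k,l)=\{z:\ az\wedge a'z=kaz=la'z\ \text{ in }A(z)\}.$$

### Weak independence

For random variables, write $\xi\perp_\zeta\eta$ if almost surely the conditional law of $(\xi,\eta)$ given $\zeta$ is absolutely continuous with respect to some product measure. It is then absolutely continuous with respect to the product of its own marginals. So an equivalent condition is
$$\operatorname{law}(\xi\mid\zeta,\eta)\ll\operatorname{law}(\xi\mid\zeta)\quad\text{almost surely.}$$

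**Lemma 2.1.**

* (a) *The relation is symmetric and follows from ordinary conditional independence. It survives replacing $\eta$ by a function of $(\zeta,\eta)$.*
* (b) *$\xi\perp_\zeta(\eta,\eta')$ if and only if $\xi\perp_\zeta\eta$ and $\xi\perp_{\zeta,\eta}\eta'$.*
* (c) *The relation survives passing to an absolutely continuous probability measure. It holds if it holds conditionally on each piece of a countable partition.*

*Proof.* Part (a) is immediate. For "only if" in (b), disintegrate the second factor of a dominating product measure over $\eta$. For "if", use
$$\operatorname{law}(\xi\mid\zeta,\eta,\eta')\ll\operatorname{law}(\xi\mid\zeta,\eta)\ll\operatorname{law}(\xi\mid\zeta).$$
For (c), absolute continuity passes to conditional laws, and countably many product measures are dominated by a single one. ∎

By (c), we may treat countably-valued random variables as constants. In particular, if $y\le x$ we may treat $\bar y$ as a function of $\bar x$. Inside $\perp$ we write points for their types.

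### Regular structures

A *random structure* is a structure enumerated by $\omega$, possibly with repetitions, whose diagram is a random variable. A *random point* is given by a random index.

Let $\mu$ be a probability measure on $Z$. A random structure is *regular* if it is almost surely good and all random points $u,v$ satisfy
$$\operatorname{law}(\bar u)\ll\mu,\qquad u\perp_{u\wedge v}v .$$
Regularity passes to absolutely continuous laws. A *system* is a pair $(\mathcal L,\mu)$, with $\mathcal L$ countable, such that $A(z)$ is regular for $z\sim\mu$.

Fix a system. Every term $k$ satisfies $k_*\mu\ll\mu$. So there are finite measures $\mu^k_w$, possibly zero and concentrated on $\{x:kx=w\}$, with $\mu=\int\mu^k_w\,d\mu(w)$. Put
$$\pi^{k,l}=\int\mu^k_w\times\mu^l_w\,d\mu(w).$$
If $x,y$ are random points whose types have laws $\ll\mu$, and $kx=ly=w$, then
$$x\perp_w y\iff\operatorname{law}(\bar x,\bar y)\ll\pi^{k,l}.\tag{2.1}$$
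This holds because the two conditional marginals are dominated by $\mu^k_{\bar w}$ and $\mu^l_{\bar w}$.

**Lemma 2.2 (gluing).** *Let a random structure be the union of regular substructures $B,C$ with $B\cap C=\langle w\rangle$. If $u\perp_w v$ for all random points $u\in B$ and $v\in C$, then the union is regular.*

*Proof.* Put $u'=u\wedge w$ in $B$ and $r=u'\wedge v$ in $C$. Then $\langle u\rangle\cap\langle v\rangle=\langle r\rangle$. From $u\perp_{u'}w$ and $u\perp_w v$ we get $u\perp_{u'}v$. Together with $u'\perp_r v$, this gives $u\perp_r v$. ∎

### Blocks

A *block* is a Borel rule which, given a type $d$, samples an enumerated structure $D\supseteq A(d)$, in such a way that $D$ is regular when $d\sim\mu$. We use two countable families of blocks. To sample from a finite measure, we normalise it. If that measure is zero, or a stated requirement fails, the rule returns $D=A(d)$.

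**Simple blocks.** Fix a term $k$. Given $d$, sample $z$ from $\mu^k_d$. Let $D=A(z)$, identifying $\langle kz\rangle$ with $A(d)$.

**Triangle blocks.** Fix terms $a,a',k,l,m_1,m_2$, and let $\Omega=\Omega(a,a',k,l)$. By (2.1) we can write
$$\mu{\restriction}\Omega=\int\theta_{x,y}\,d\pi^{k,l}(x,y),$$
where $\theta_{x,y}$ is a finite measure on $\{z\in\Omega:az=x,\ a'z=y\}$.

Given $d$, put $x_j=m_jd$ and require $x_1\wedge x_2=kx_1=kx_2$. Call this point $w$. Sample $y$ from $\mu^l_{\bar w}$. Then sample $z_1,z_2$ independently from $\theta_{\bar x_1,y}$ and $\theta_{\bar x_2,y}$. Glue $A(d),A(z_1),A(z_2)$ by
$$az_1=x_1,\qquad az_2=x_2,\qquad a'z_1=a'z_2 .$$
In each of the three pieces, the two glued parts meet exactly in the copy of $\langle w\rangle$. So the pieces embed in the result, with the prescribed pairwise intersections.

We check regularity on the event that the rule succeeds. The pair $(\bar x_j,y)$ has law $\ll\pi^{k,l}$, so $z_j$ has law $\ll\mu$, and each piece is regular. We have $y\perp_w d$, hence $y\perp_{x_j}d$. With $x_1\perp_w x_2$, this gives $x_1\perp_w(x_2,y)$, hence $x_1\perp_y x_2$. Each $z_j$ is conditionally independent of everything else given $(\bar x_j,y)$. Lemma 2.1(b) now gives $z_j\perp_{x_j}d$ and $z_1\perp_y z_2$. Apply Lemma 2.2 to each pair of pieces.

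## 3. Extending a system

### The initial system

Let $\Gamma$ be the free group on $\gamma_0,\gamma_1,\dots$, and let $\Sigma=\{\gamma_n^{\pm1}:n<\omega\}$. The language $\mathcal L_0$ has function symbols $b$ and $c_\delta$ for $\delta\in\Sigma$. Consider the triples $(j,\gamma,n)$, where $j,n<\omega$ and $\gamma$ is a product of exactly $n$ elements of $\Sigma$, not necessarily reduced. Put
$$b(j,\gamma,n)=(j+1,1,0),\qquad c_\delta(j,\gamma,n)=(j,\delta\gamma,n+1).$$
All points have the same type $z_*$, and $bc_\delta x=bx<x$.

This structure is good. Points with different $j$ are comparable. For equal $j$, we have $(\gamma',n')\le(\gamma,n)$ exactly when $n'\ge n+\operatorname{dist}(\gamma,\gamma')$, where $\operatorname{dist}(\gamma,\gamma')=|\gamma'\gamma^{-1}|$ is a tree metric. If these two points are incomparable, let $r=(n+n'+\operatorname{dist}(\gamma,\gamma'))/2$, an integer. Let $\varepsilon$ be the point of the geodesic $[\gamma,\gamma']$ at distance $r-n$ from $\gamma$. For every $\tau\in\Gamma$,
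$$\max\{n+\operatorname{dist}(\gamma,\tau),\ n'+\operatorname{dist}(\gamma',\tau)\}=r+\operatorname{dist}(\varepsilon,\tau).$$
So $(\varepsilon,r)$ is the meet.

Thus the point mass $\mu_0$ at $z_*$ gives a system. From now on, every language contains $\mathcal L_0$ and every point has $\mathcal L_0$-type $z_*$.

Call $x,x'$ *linked* if $c_ux=c_{u'}x'$ for some words $u,u'$ over $\Sigma$, and then put $[x':x]=u'^{-1}u\in\Gamma$. Any two points $c_ux,c_vx$ have a common image under further such maps, and $c_ux=c_vx$ implies $u=v$ in $\Gamma$. Hence linkage is an equivalence relation and $[\cdot:\cdot]$ is a well-defined cocycle. The map $b$ is constant on each linkage class. A class that meets two substructures meets their intersection.

### Sites

Sites are the places where blocks will be attached. A *site system* for $(\mathcal L,\mu)$ consists of a countable set $I$, terms $\rho_i,\sigma_i$ for $i\in I$, and Borel sets $R_{i,j,m}\subseteq Z$ for $i,j\in I$ and terms $m$.

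A *token at $x$* is a pair $(i,x)$ with $\rho_ix<\sigma_ix$. It *reduces* to a token $(j,y)$ if $y=mx$ for some $m$ with $\bar x\in R_{i,j,m}$. We require the following in $A(z)$, for almost every $z$:

* reduction is reflexive and transitive;
* reduction preserves the two points $\rho_ix$ and $\sigma_ix$;
* any two reducts of a token have a common reduct.

In a regular structure, having a common reduct is then almost surely an equivalence relation on tokens. Its classes are the *sites*. A site $e$ determines points $\rho e<\sigma e$ below all its tokens. It *lies in* a substructure if it has a token there.

The sites of a substructure are naturally the sites lying in it. **A site lying in two substructures lies in their intersection**, as one sees by taking a common reduct.

In the *trivial* site system, $I$ consists of all pairs of terms, and $(i,x)$ reduces to $(j,y)$ whenever $y\le x$ and the two designated points agree. Its sites are just the pairs of points $\rho<\sigma$.

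### The construction

Fix a system, a site system, and a Borel map $\varphi:Z\to\operatorname{Hom}(\Gamma,\operatorname{Isom}(\mathbb R^3))$. Let $A=A^0$ be regular.

Obtain $A^{n+1}$ from $A^n$ as follows. Take each site $e$ of $A^n$ that was not treated earlier. Run every simple block and every triangle block infinitely often on the type of $\rho e$, with all runs independent. Glue the results to $A^n$ along $\langle\rho e\rangle$, keeping them otherwise disjoint. Let $W_e$ be the set of new points attached at $e$. Interleaving the enumerations of the blocks gives an enumeration $(e_r)_{r<\omega}$ of $W_e\cup\langle\rho e\rangle$.

By Lemma 2.2, applied one block at a time, each $A^n$ is regular. So their union is a regular $\mathcal L$-structure. Expand the union to an $\mathcal L^+$-structure $A^+$ by adding three things.

* **Functions.** Put $g_{i,r}(x)=e_r$ if $(i,x)$ is a token with site $e$, and $g_{i,r}(x)=x$ otherwise.
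* **Uniform labels.** Give each point an independent uniformly distributed element of $2^\omega$.
* **Poisson labels.** In each linkage class, independently, give one point $x$ a Poisson point process $\Pi(x)\subseteq\mathbb R^3$ of intensity one. For the other points of the class, put $\Pi(x')=\varphi(\overline{bx})([x':x])\,\Pi(x)$.

Labels are coded by countably many predicates. The Poisson process is invariant under isometries, so the law of the labels does not depend on the choice of the points $x$.

In the rest of this section, $\langle x\rangle$ and $\bar x$ refer to $\mathcal L$, while $\langle x\rangle^+$ and $x^+$ refer to $\mathcal L^+$.

A site that first appears in $A^{n+1}$ has tokens in exactly one of the sets $W_e$ added at that step, since otherwise it would lie in $A^n$. Call it a *child* of that $e$. The *tree* $T_e$ is the union of the sets $W_{e'}$, where $e'$ ranges over $e$ and its descendants. We record three facts.

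* **(F1)** Both $T_e\cup\langle\rho e\rangle$ and the complement of $T_e$ are $\mathcal L$-substructures.
* **(F2)** A site lying in $T_e\cup\langle\rho e\rangle$ either lies in $\langle\rho e\rangle$ or is a proper descendant of $e$. All tokens of a proper descendant of $e$ are in $T_e$.
* **(F3)** $\sigma e\notin T_e\cup\langle\rho e\rangle$.

For (F1), if $v\in W_{e'}$ then $\langle v\rangle\subseteq W_{e'}\cup\langle\rho e'\rangle$; iterate this along the ancestors of $e'$. For (F2), a site with a token at such a $v$ is a child of $e'$ or lies in $\langle\rho e'\rangle$, and induction gives the first assertion. If $W_{e'}\subseteq T_e$ and a child of $e'$ had a token outside $T_e$, then (F1) would put a common reduct in $\langle\rho e'\rangle$, which is impossible for a child. Fact (F3) holds because $\sigma e>\rho e$ is present before $T_e$ is attached.

**Lemma 3.1.** *Almost surely the following hold, with $\le$ and $\wedge$ computed in $A^+$.*

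1. *$\langle x\rangle^+$ is the disjoint union of $\langle x\rangle$ and the trees $T_e$ for $e$ lying in $\langle x\rangle$. In particular, $\langle x\rangle^+\cap A\subseteq\langle x\rangle$.*
2. *$A^+$ is good. Incomparable points have the same meet as in $\mathcal L$. The order and meets of $A$ are unchanged.*
3. *Let $e$ be a site of $A$, $v\in T_e$ and $u\in A$. If $u\ge v$, then $u\ge\sigma e$. Otherwise $u\wedge v\in\langle\rho e\rangle$.*
4. *Let $e$ be a site of $A$ and $y\in W_e$. If $v\ge y$ and $v\ge\sigma e$, then $e$ lies in $\langle v\rangle\cap A$.*

*Proof.* (1) The union is generated by $x$, and it is closed by (F1) and (F2). Let $e$ lie in $\langle x\rangle$. If $\langle x\rangle$ met $T_e$, then (F1) would give $x\in T_e$ and $\sigma e\in\langle x\rangle\subseteq T_e\cup\langle\rho e\rangle$, contrary to (F3). Two trees are disjoint unless one site descends from the other, and (F2) now excludes this for sites lying in $\langle x\rangle$.

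We also have:
$$T_e\cup\langle\rho e\rangle^+\text{ is an }\mathcal L^+\text{-substructure that omits }\sigma e.\tag{3.1}$$
Closure follows from (F1) and (F2). It omits $\sigma e$ by (F3) and by (1) applied to $\sigma e$.

(2) If $y\in T_e$ with $e$ lying in $\langle x\rangle$, then $x\notin\langle y\rangle^+$ by (3.1). This proves antisymmetry. Let $x,y$ be incomparable. By (F1), $\langle y\rangle$ misses the trees at sites lying in $\langle x\rangle$, and vice versa. By (F2), a tree of the first kind meets one of the second kind only if their sites are equal. Such a site lies in $\langle x\rangle\cap\langle y\rangle$. Now apply (1).

(3) By (1), $u\ge v$ exactly when $e$ lies in $\langle u\rangle$, and then $u\ge\sigma e$. Otherwise $u\wedge v\in A$ by (2), so $u\wedge v\in\langle\rho e\rangle$ by (3.1) and (1).

(4) By (3.1), $v\notin T_e$, so $y\notin\langle v\rangle$. Hence $y\in T_{e'}$ for some $e'$ lying in $\langle v\rangle$. Since $e$ has no proper ancestor, $e'=e$. ∎

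Let $K(z)$ be the law of the $\mathcal L^+$-type of the root in $A(z)^+$, and put $\mu^+=\int K(z)\,d\mu(z)$.

**Lemma 3.2.** *For each $\mathcal L$-term $k$, we have $k_*K(x)=K(kx)$ almost everywhere. Disintegrate*
$$K(x)=\int K^k(x,w^+)\,dK(kx)(w^+),$$
*and for $kx=ly=w$ put*
$$J(x,y)=\int K^k(x,w^+)\times K^l(y,w^+)\,dK(w)(w^+).$$
*Then:*

* (a) *For almost every $z\in\Omega(a,a',k,l)$, the image of $K(z)$ under $(a,a')$ is $J(az,a'z)$.*
* (b) *$(\mu^+)^k_{w^+}=\int K^k(x,w^+)\,d\mu^k_w(x)$, where $w$ is the $\mathcal L$-reduct of $w^+$. Also $(\pi^+)^{k,l}=\int J\,d\pi^{k,l}$.*
* (c) *$(\mathcal L^+,\mu^+)$ is a system.*

*Proof.* Let $A=A(z)$ with $z\sim\mu$. Use the enumerations to give every site and point of $A^+$ an address, a finite sequence of integers recording its line of descent. Let $x,y$ be the points at two fixed addresses, on the event that they exist. Let $E$ be the finite set of sites $e$ with $x\in T_e$ or $y\in T_e$. Let $B$ be the enumerated $\mathcal L$-structure $A\cup\bigcup_{e\in E}W_e$.

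The children of $e$ are the sites of $W_e\cup\langle\rho e\rangle$ that do not lie in $\langle\rho e\rangle$. Thus the construction is a branching process, in which $T_e$ is produced from the type of $\rho e$ by fresh randomness. Given $B$, the trees at the sites of $B$ outside $E$ are independent and have their usual laws.

Suppose that $x=y$, or that $x,y\in A$, or that $x,y$ are incomparable in $A^+$. By Lemma 3.1(1), each of these events is determined by $B$, and on each of them no site of $E$ lies in $\langle x\rangle$ or $\langle y\rangle$. So, given $B$, the structure $\langle x\rangle^+$ is produced from $\langle x\rangle$ by the recipe defining $K$. Hence $x^+$ has conditional law $K(\bar x)$, and likewise for $y$.

Let $w=kx=ly$ be the $\mathcal L$-meet. In all three cases $\langle x\rangle^+\cap\langle y\rangle^+=\langle w\rangle^+$. So the trees, points and linkage classes used by both $x^+$ and $y^+$ are exactly those used by $w^+$. The remaining data are sampled independently. Therefore
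$$\operatorname{law}(x^+,y^+\mid B)=J(\bar x,\bar y).\tag{3.2}$$

Taking $x,y\in A$ proves the first assertion and (a). Part (b) follows by substituting the disintegrations and applying Fubini's theorem.

For (c), note that the root generates $A^+$. Taking $x=y$ shows that every point has a type with law $\ll\mu^+$. For incomparable $x,y$, statements (2.1), (3.2) and (b) give $\operatorname{law}(x^+,y^+)\ll(\pi^+)^{k,l}$, so $x^+\perp_{w^+}y^+$. For comparable points, weak independence over the meet is trivial. There are only countably many addresses, so Lemma 2.1(c) finishes the proof. ∎

## 4. The iteration

Define systems $(\mathcal L_\alpha,\mu_\alpha)$ for $\alpha<\omega_1$, with type spaces $Z_\alpha$. Start with $(\mathcal L_0,\mu_0)$ and pass from $\alpha$ to $\alpha+1$ by Section 3. At limits, take the union of the languages and the inverse limit of the measures. We identify subsets of $Z_\alpha$ with their preimages at later stages.

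The data for each step are chosen by bookkeeping. Take the symbols of $\mathcal L_\alpha$ to be ordinals below $\omega\cdot(1+\alpha)$. By $\diamondsuit$, fix a sequence $(\Delta_\alpha)$ such that every function $\Delta:\omega_1^{<\omega}\to H(\omega_1)$ satisfies $\Delta{\restriction}\alpha^{<\omega}=\Delta_\alpha$ for stationarily many $\alpha$.

* If $\alpha$ is a limit and $\Delta_\alpha$ lists the terms and Borel codes of a site system for $(\mathcal L_\alpha,\mu_\alpha)$ with index set $\alpha$, use that site system. Otherwise use the trivial one.
* Using CH, arrange that every Borel map $\varphi:Z_\alpha\to\operatorname{Hom}(\Gamma,\operatorname{Isom}(\mathbb R^3))$ is used at some stage $\beta\ge\alpha$.

**Lemma 4.1.** *Each $(\mathcal L_\beta,\mu_\beta)$ is a system. For $\alpha\le\beta$ and $\mathcal L_\alpha$-terms $a,a',k,l$, the following hold.*

* (a) *For almost every $w$, the measure $\mu^k_{\beta,w}$ projects to $\mu^k_{\alpha,w\restriction\alpha}$.*
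* (b) *Let $p\subseteq\Omega(a,a',k,l)$ be Borel in $Z_\alpha$. If $(a,a')_*(\mu_\alpha{\restriction}p)$ has density $h$ with respect to $\pi_\alpha^{k,l}$, then $(a,a')_*(\mu_\beta{\restriction}p)$ has density $h(x{\restriction}\alpha,y{\restriction}\alpha)$ with respect to $\pi_\beta^{k,l}$.*

*Proof.* We use induction on $\beta$. Successor steps follow from Lemma 3.2; for (b), both measures are extended by the same kernel $J$.

Let $\beta$ be a limit. Goodness persists because order and meets never change. For almost every $w$, the measures $\mu^k_{\gamma,w\restriction\gamma}$ with $\alpha\le\gamma<\beta$ are consistent. Their inverse limit is concentrated on $\{x:kx=w\}$, and its integral over $w$ is $\mu_\beta$, as one checks on cylinder sets. This proves $k_*\mu_\beta\ll\mu_\beta$ and (a).

Consequently $\pi_\beta^{k,l}$ projects to each $\pi_\gamma^{k,l}$, so (b) can also be checked on cylinder sets. Any two terms $a,a'$ belong to some $\mathcal L_\alpha$ with $\alpha<\beta$, and countably many sets $\Omega(a,a',k,l)$ cover almost all of $Z_\alpha$. Hence (b) and (2.1) give regularity. ∎

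Let $\mathcal L=\bigcup_{\alpha<\omega_1}\mathcal L_\alpha$. From now on, terms and types refer to $\mathcal L$, and a *Borel set* is one that comes from some $Z_\alpha$ and is coded in $V$. The measures $\mu_\alpha$ define a measure $\mu$ on these sets. Its measure algebra $\mathbb B$ is complete, ccc and of size $\aleph_1$.

Each term $k$ induces a complete homomorphism $k^{-1}:\mathbb B\to\mathbb B$. By Lemma 4.1(a) with $\alpha=0$, **the maps $b$ and $c_\delta$ preserve $\mu$**. The same lemma shows that
$$k_!p=\{w:\mu^k_w(p)>0\}$$
does not depend on the stage at which it is computed. It is the least $q\in\mathbb B$ with $p\le k^{-1}q$.

A type $x$ in an extension of $V$ is *generic* if it avoids all null Borel sets. Equivalently, it determines a $V$-generic filter on $\mathbb B$. Then every $mx$ is generic, and all the almost sure statements above hold for $x$.

The uniform labels give distinct points of $A(x)$ distinct types. So we identify $A(x)$ with the set of types $\langle x\rangle=\{mx:m\text{ a term}\}$. Let $\langle x\rangle_\alpha$ be the $\mathcal L_\alpha$-substructure generated by $x$. These countable sets form a continuous chain, and Lemma 3.1 describes each successor step. In particular,
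$$u,v\in\langle x\rangle_\alpha\ \Longrightarrow\ u\wedge v\in\langle x\rangle_\alpha\ \text{ and }\ (u\le v\iff u\in\langle v\rangle_\alpha).\tag{4.1}$$

Every block is run infinitely often at every site. So generic types have the following property.

> **(R)** Let $e$ be a site of $\langle x\rangle_\alpha$. If a Borel event has positive probability for some stage $\alpha$ block run on the type of $\rho e$, then one of the runs at $e$ realises that event.

**Lemma 4.2.** *Let $u$ be generic, let $w\le d<u$, and suppose $w\in k_!p$. Then there is $z\le u$ with $z\in p$, $kz=w$ and $z\wedge d=w$.*

*Proof.* Take a successor $\alpha$ such that $k,p$ belong to stage $\alpha$ and $w,d\in\langle u\rangle_\alpha$. The pair $w<u$ is a site of the trivial site system. By (R), some simple block there has its root $z$ in $p$, with $kz=w$. Either $z=w$, or $z$ is a new point and Lemma 3.1(3) gives $z\wedge d=w$. ∎

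## 5. The model

A forcing condition is a tuple $(a_0,\dots,a_{n-1};p)$, where the $a_j$ are terms and $0\ne p\in\mathbb B$. Its extensions are the conditions $(a_0,\dots,a_{n'-1};p')$ with $n'\ge n$ and
$$p'\le(a_n\cdots a_{n'-1})^{-1}p.$$

A generic filter $G$ determines terms $a_n$ and generic types $z_n$ with $z_n=a_nz_{n+1}$. Put
$$X=\bigcup_n\langle z_n\rangle.$$
This is a good structure, directed upwards. It has no maximal point, because any condition can be extended by the term $b$.

Let $N$ be the class of sets that are hereditarily definable in $V[G]$ from ordinals, $X$ and finitely many members of $X$. It is a model of ZF containing $X$ and each $V[x]$ for $x\in X$.

Let $(f_\xi)_{\xi\in\mathrm{Ord}}$ be the canonical enumeration of the functions on $X$ that are definable from $X$ and ordinals. Say that $x$ *supports* $t$ if $t=f_\xi(x)$ for some $\xi$. Equivalently, $t$ is definable from $X$, $x$ and ordinals. Any point above a support is a support, and every member of $N$ has a support.

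**Lemma 5.1.** *For each formula $\psi$ with ordinal parameters there is a Borel set $\|\psi\|$, obtained in $V$ uniformly from the parameters, such that for every generic $G$ and every $x\in X$,*
$$V[G]\models\psi(X,x)\iff x\in\|\psi\|.$$

*Proof.* Deleting the initial terms is an isomorphism from the cone below $(a_0,\dots,a_{n-1};1)$ onto the whole forcing. It shifts the sequence $(z_j)$ and leaves $X$ and $V[G]$ unchanged.

Suppose $(\vec a;p)$ forces $\psi(X,z_0)$, and let $a$ be the composite of $\vec a$. We claim that $(\varnothing;a_!p)$ also forces it. Otherwise some extension $(\vec a';p')$ of $(\varnothing;a_!p)$ forces the negation, and $0\ne a'_!p'\le a_!p$.

Take a generic type $u$ with $bu\in a'_!p'$, and apply Lemma 4.2 twice with $w=d=bu$. This gives terms $m,m'$ for which
$$q=\{z:\ mz\in p,\ m'z\in p',\ amz=a'm'z\}$$
is non-null. Shifting $(\vec a,m;q)$ shows that $(\varnothing;q)$ forces $\psi(X,amz_0)$. Shifting $(\vec a',m';q)$ shows that it forces $\neg\psi(X,a'm'z_0)$. This contradiction proves the claim.

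It follows that the $p$ for which $(\varnothing;p)$ decides $\psi(X,z_0)$ are dense in $\mathbb B$. Let $\|\psi\|$ be the supremum of those that force it. This works for $x=z_0$. Any $x=mz_n$ is the first member of the generic sequence $(x,z_n,z_{n+1},\dots)$, which gives the same $X$ and $V[G]$. ∎

We shall use three consequences.

* **(T1)** A Borel property that is forced to hold throughout $X$ holds almost everywhere. Indeed, $(\varnothing;p)$ forces $z_0\in p$.
* **(T2)** A set of ordinals supported by $x$ belongs to $V[x]$, which is a ccc extension satisfying CH. Hence $N$ has the same alephs as $V$, and $\omega_2$ does not inject into its reals.
* **(T3)** Consider a function on $X$ given by a fixed definition from $X$ and ordinals. If its values are ordinals, then by ccc its range is forced to lie in a fixed countable set in $V$. If its values are reals, then it agrees with a Borel function.

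**Lemma 5.2.** $N\models\mathsf{AC}_{\mathrm{WO}}$.

*Proof.* Let $(Y_\eta)_{\eta<\kappa}=f_\xi(s_0)$ be a sequence of nonempty sets in $N$, and fix $s>s_0$. Given $\eta$, some member of $Y_\eta$ has the form $f_\zeta(z)$ with $kz=s_0$ for a term $k$. Put
$$p=\|f_\zeta(x)\in f_\xi(kx)(\eta)\|.$$
Then $z\in p$, so $s_0\in k_!p$. Lemma 4.2 gives $z'\le s$ in $p$ with $kz'=s_0$. Thus each $Y_\eta$ has a member supported by $s$. Choose the first one in the enumeration $(f_\zeta(s))_\zeta$. ∎

**Lemma 5.3.** *If $x$ and $y$ support $t$, then so does $w=x\wedge y$.*

*Proof.* Write $x=az$, $y=a'z$ and $w=kx=ly$, with $z\in X$. Write $t=f_\xi(x)=f_\eta(y)$. Let $p$ be the Borel set of those $v\in\Omega(a,a',k,l)$ satisfying $f_\xi(av)=f_\eta(a'v)$, in the sense of Lemma 5.1.

Work at a stage $\alpha$ containing $p$ and these terms. Let $h$ be the density in Lemma 4.1(b), and put $H_{x'}=\{y':h(x',y')>0\}$. Enumerate the clopen subsets of $Z_\alpha$ as $(C_n)$, and put
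$$q_n=\{x':\ \mu^l_{kx'}(H_{x'}\cap C_n)>\tfrac12\mu^l_{kx'}(C_n)\}.$$
For almost every $v\in p$, the set $H_{av}$ has positive $\mu^l_{kav}$-measure, and so $av$ belongs to some $q_n$. Fix $n$ with $x\in q_n$. We show that $f_\xi$ is constant on
$$Q=\{x'\in X\cap q_n:\ kx'=w\}.$$
This suffices, since $t$ is then definable as that constant value.

First let $x_1,x_2\in Q$ with $x_1\wedge x_2=w$. By the definition of $q_n$,
$$\mu^l_w(H_{x_1}\cap H_{x_2})>0.\tag{5.1}$$
Choose $u>d\ge x_1,x_2$. Choose a successor $\beta\ge\alpha$ such that $d\in\langle u\rangle_\beta$ and $x_j=m_jd$ for $\mathcal L_\beta$-terms $m_j$. By Lemma 4.1, at stage $\beta$ we have $\theta_{x',y'}(p)=h(x'{\restriction}\alpha,y'{\restriction}\alpha)$ almost everywhere, and (5.1) still holds.

So the triangle block run on $d$ has $z_1,z_2\in p$ with positive probability. By (R) at the site $d<u$, such points exist in $X$. They give
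$$f_\xi(x_1)=f_\eta(a'z_1)=f_\eta(a'z_2)=f_\xi(x_2).$$

For arbitrary $x_1,x_2\in Q$, take $d\ge x_1,x_2$. Lemma 4.2 gives $x_3\in Q$ with $x_3\wedge d=w$. Apply the first case to $(x_1,x_3)$ and to $(x_2,x_3)$. ∎

## 6. Coding sets by points

A *filter* is a nonempty subset of $X$ closed upwards and under meets. A filter $F$ is *generated in* $B\subseteq X$ if every member of $F$ is above a member of $F\cap B$.

**Lemma 6.1.** *A filter $F$ supported by a point $x\in F$ is generated in some $\langle x\rangle_\alpha$.*

*Proof.* By (T2), $F\cap\langle x\rangle$ belongs to $V[x]$. We work there and write $A_\alpha=\langle x\rangle_\alpha$.

We first claim that for each $v\in\langle x\rangle\setminus A_\alpha$ there is $r\in A_\alpha$ such that $r\not\le v$, but $r\le u$ whenever $v\le u\in A_\alpha$. Use induction on the $\gamma\ge\alpha$ with $v\in A_{\gamma+1}\setminus A_\gamma$. Let $e$ be the site of $A_\gamma$ with $v\in T_e$. By Lemma 3.1(3), the points of $A_\gamma$ above $v$ are above $\sigma e$, and those below $v$ are below $\rho e<\sigma e$. If $\sigma e\in A_\alpha$, take $r=\sigma e$. Otherwise take the $r$ that the induction provides for $\sigma e$.

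Suppose the lemma fails. For each $\alpha$, choose $v_\alpha\in F\cap\langle x\rangle$ that is above no member of $F\cap A_\alpha$, and that appears at the least possible stage $\gamma+1$. Then $v_\alpha\le u$ for every $u\in F\cap A_\alpha$. Otherwise Lemma 3.1(3) would put $u\wedge v_\alpha$ in $A_\gamma$, contradicting minimality.

The claim therefore gives a lower bound $r_\alpha\in A_\alpha$ of $F\cap A_\alpha$ with $r_\alpha\not\le v_\alpha$. By Fodor's lemma, $r_\alpha$ takes a single value $r$ on an unbounded set. Then $r$ is a lower bound of all of $F\cap\langle x\rangle$, a contradiction. ∎

**Lemma 6.2.** *A filter $F$ generated both in $\langle x\rangle_\alpha$ and in $\langle x'\rangle_\alpha$ meets their intersection.*

*Proof.* Since $x\wedge x'\in F$, there is a least $\beta\ge\alpha$ for which $F$ contains a point $v\in\langle x\rangle_\beta\cap\langle x'\rangle_\beta$. Suppose $\beta>\alpha$. Then $\beta=\gamma+1$ for some $\gamma$.

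Choose $u\le u'\le v$ in $F$, with $u'\in\langle x'\rangle_\alpha$ and $u\in\langle x\rangle_\alpha$. By (4.1), $u'\in\langle v\rangle_\beta\subseteq\langle x\rangle_\beta$, and then $u\in\langle u'\rangle_\beta$. Lemma 3.1(1), applied with $A=\langle x\rangle_\gamma$, gives $u\in\langle u'\rangle_\gamma\subseteq\langle x'\rangle_\gamma$. This contradicts the choice of $\beta$. ∎

**Lemma 6.3.** *Let $e$ be a site of $\langle x\rangle_\alpha$ and $y\in W_e$. A point $v\in X$ is above both $y$ and $\sigma e$ if and only if it is above a token of $e$ in $\langle x\rangle_\alpha$.*

*Proof.* The "if" direction is clear. For the converse, replace $v$ by $v\wedge x$. Suppose $v\in T_{e'}$ for a site $e'$ of $\langle x\rangle_\gamma$ with $\gamma>\alpha$. By Lemma 3.1(3), $v\wedge\rho e'$ lies in $\langle x\rangle_\gamma$ and is still above $y$ and $\sigma e$. After finitely many such replacements we have $v\in\langle x\rangle_{\alpha+1}$. Now apply Lemma 3.1(4). ∎

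### Site systems that describe sets

An *index* is a triple $i=(\xi,\rho,\sigma)$ consisting of an ordinal and two terms. For $x\in X$ with $\rho x<\sigma x$, call $(i,x)$ a token with *value* $(f_\xi(x),\rho x,\sigma x)$. Put
$$F(i,x)=\{v\ge\sigma x:\ v\text{ supports }f_\xi(x)\}.$$
This set depends only on the value, and it is a filter by Lemma 5.3.

By Lemmas 5.1 and 6.1 and (T3), we can fix the following data in $V$. Their stated properties are forced to hold for all tokens.

* An ordinal $\alpha(i)<\omega_1$ such that $F(i,x)$ is generated in $\langle x\rangle_{\alpha(i)}$.
* For each term $m$, a countable set $I(i,m)$ of indices. Whenever $mx\in F(i,x)$, some token $(j,mx)$ with $j\in I(i,m)$ has the same value as $(i,x)$.
* The Borel set $R_{i,j,m}$ expressing that $(i,x)$ and $(j,mx)$ are tokens with the same value.

Call a countable set $I$ of indices *$\alpha$-closed* if the following hold for all $i,j\in I$ and all $\mathcal L_\alpha$-terms $m$: we have $\alpha(i)\le\alpha$ and $I(i,m)\subseteq I$, and the terms of $i$ and the set $R_{i,j,m}$ belong to stage $\alpha$.

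An $\alpha$-closed set gives a site system for $(\mathcal L_\alpha,\mu_\alpha)$. By (T1), it suffices to check the axioms in $X$. The first two are clear. For the third, reducts of $(i,x)$ at $y$ and $y'$ have a common reduct at $y\wedge y'\in F(i,x)\cap\langle x\rangle_\alpha$.

Every index $i$ belongs to a set $\{i_\eta:\eta<\omega_1\}\in V$ closed under all the operations $I(\cdot,m)$. For club many $\alpha$, the set $\{i_\eta:\eta<\alpha\}$ is $\alpha$-closed. By the choice of $(\Delta_\alpha)$, there are therefore unboundedly many stages $\alpha$ whose site system comes from an $\alpha$-closed set containing $i$. Call these stages *suitable for $i$*.

Given $s_0<s$ in $X$ and $i=(\xi,\rho,\sigma)$, put
$$S_i=\{f_\xi(x):\ x\in X,\ \rho x=s_0,\ \sigma x=s\}.$$
Every member of $N$ has a support above $s$, and so belongs to some $S_i$.

**Proposition 6.4.** *Let $Y\subseteq X$ be supported by $s_0$, with $Y\not\subseteq\langle s_0\rangle$. Let $H\in V$ be a set of at most $\aleph_1$ indices. Then there is an injection $\bigcup_{i\in H}S_i\to Y$ supported by $s$.*

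*Proof.* Write $Y=f_\eta(s_0)$. Choose $z\in X$ and terms $k,m$ with $kz=s_0$ and $mz\in Y\setminus\langle s_0\rangle$. Put
$$p=\|mx\in f_\eta(kx)\text{ and }mx\not\le kx\|.$$
Then $s_0\in k_!p$. In $V$, choose distinct stages $\alpha_i$ for $i\in H$, each suitable for $i$ and large enough to contain $k$, $m$ and $p$.

*Step 1: defining the codes.* Fix $i\in H$ and $t\in S_i$, and let $\alpha=\alpha_i$. Take a token $(i,x)$ with value $(t,s_0,s)$, and let $e$ be its site in $\langle x\rangle_\alpha$. Put
$$W(i,t)=W_e=\{g_{i,r}(x):r<\omega\}\setminus\langle s_0\rangle_\alpha,$$
using the functions added at stage $\alpha$.

The sequence $(g_{i,r}(x))_r$ does not depend on $x$. Indeed, suppose $(i,x')$ has the same value. Lemma 6.2 gives a point of $F(i,x)$ in $\langle x\rangle_\alpha\cap\langle x'\rangle_\alpha$. The two tokens have a common reduct there, and the functions $g$ respect reduction.

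The set $W(i,t)$ meets $Y$. By (R), a simple block at $e$ has a root $z'\in p$ with $kz'=s_0$. Then $mz'\in Y\cap W_e$.

*Step 2: the codes are disjoint.* Suppose $y\in W(i,t)\cap W(i',t')$. Let $(i,x)$ and $(i',x')$ be corresponding tokens, and assume $\alpha=\alpha_i\le\beta=\alpha_{i'}$. The tokens of the site of $(i,x)$ in $\langle x\rangle_\alpha$ sit exactly at the points of $F(i,x)\cap\langle x\rangle_\alpha$, and similarly for $(i',x')$. So Lemma 6.3 gives
$$F(i,x)=\{v:\ v\ge y\text{ and }v\ge s\}=F(i',x').$$

By Lemma 6.2, this filter has a point $v$ in $\langle x\rangle_\beta\cap\langle x'\rangle_\beta$. Lowering $v$ within the filter and using (4.1), we may assume that $v\in\langle x\rangle_\alpha\cap\langle x'\rangle_\beta$. Then $(i,x)$ reduces to a token at $v$, so $y\in\langle v\rangle_{\alpha+1}$.

If $\alpha<\beta$, this gives $y\in\langle x'\rangle_\beta$. That is impossible, since $W(i',t')$ is disjoint from $\langle x'\rangle_\beta$. Hence $\alpha=\beta$ and $i=i'$. Now both tokens determine sites of $\langle x'\rangle_\alpha$, and $y$ is a new point at each of them. The sites are therefore equal, so $t=t'$.

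*Step 3: the injection.* Given $t$, take the least $i\in H$ with $t\in S_i$. Send $t$ to the first point of $Y\cap W(i,t)$ in the sequence of Step 1. This map is injective and supported by $s$. ∎

## 7. Proof of Theorem A

Part (1) is Lemma 5.2.

**Part (3).** Suppose it fails in $N$. Countable choice holds there, so Lebesgue measure is regular. Hence there are a rational $r$, an open set $U$, a compact set $Q$, disjoint sets $E_n\subseteq U$ and isometries $\iota_n$ such that
$$Q\subseteq\bigcup_n\iota_nE_n,\qquad\operatorname{vol}U<r<\operatorname{vol}Q .$$
For this fixed $r$, call any such tuple $(U,Q,(E_n),(\iota_n))\in N$ *bad*.

Choose $\xi$ such that $f_\xi(s)$ is bad for some $s\in X$. Put $p_0=\|f_\xi(x)\text{ is bad}\|$ and $p=b^{-1}p_0$. Then $\mu(p)=\mu(p_0)>0$. Writing $c_n=c_{\gamma_n}$, we have $c_n^{-1}p=p$, since $bc_n=b$.

By (T3), the isometries and the codes for $U$ and $Q$ in $f_\xi(x)$ are Borel functions of $x\in p_0$. Let $\alpha$ be a stage containing these functions and $p_0$. Let $\varphi(x)$ be the homomorphism $\gamma_n\mapsto\iota_n$ for $x\in p_0$, and the trivial homomorphism otherwise.

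This map $\varphi$ is used at some stage $\beta\ge\alpha$. Let $\Pi(z)$ be the Poisson label that the root receives in that step. Given $z{\restriction}\beta$, it is a Poisson process of intensity one.

For $z\in X\cap p$, use the bad tuple $f_\xi(bz)$ to define
$$\nu_n(z)=|\Pi(z)\cap E_n|,\qquad\nu_n'(z)=|\Pi(z)\cap\iota_nE_n| .$$
Although $E_n$ need not be measurable, these are Borel functions of $z$ by (T3). Since $bc_nz=bz$ and $\Pi(c_nz)=\iota_n\Pi(z)$, we have
$$\nu_n'(c_nz)=\nu_n(z),\qquad\sum_n\nu_n(z)\le|\Pi(z)\cap U|,\qquad\sum_n\nu_n'(z)\ge|\Pi(z)\cap Q|.$$
By (T1), these relations hold almost everywhere on $p$. Each $c_n$ preserves $\mu$, so integrating in $V$ gives
$$r\mu(p)<\int_p\operatorname{vol}Q\le\sum_n\int_p\nu_n'=\sum_n\int_p\nu_n\le\int_p\operatorname{vol}U<r\mu(p).$$
This contradiction proves (3).

A Vitali set would make $[0,1)$ countably equidecomposable with $[0,2)$. Multiplying by a square would then contradict (3). So $N$ has no Vitali set, and its reals are not well-orderable.

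**Part (2).** The set $X\times\omega_1$ is covered by the ranges of the functions $x\mapsto(x,\eta)$ for $\eta<\omega_1$. By (T2), $\mathbb R^N$ is covered by the ranges of the functions $x\mapsto\tau^x$, where $\tau$ runs through the $\aleph_1$ nice $\mathbb B$-names for reals.

Fix any $s_0<s$. Composing these functions with all terms shows that each of the two sets is covered by the $S_i$ for a definable $\omega_1$-sequence of indices. By (T2) and ccc, these indices lie in a set $H\in V$ of size $\aleph_1$.

Now let $Y\in N$ be a non-well-orderable subset of $X$, supported by $s_0$. It is not contained in the well-orderable set $\langle s_0\rangle$. Proposition 6.4 therefore gives $|X\times\omega_1|\le|Y|$ in $N$, and hence
$$|Y|=|X|=|X\times\omega_1|.$$
Applied to $X$ itself, the proposition gives $|\mathbb R|\le|X|$. As $\mathbb R$ is not well-orderable, we obtain $|\mathbb R|=|X|=|\mathbb R\times\omega_1|$.

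Finally, partition any $T\in N$ according to the least $i$ with $t\in S_i$. This is a well-ordered partition in $N$. Each piece injects into $X$, so it is well-orderable or equipotent with $\mathbb R$. Use $\mathsf{AC}_{\mathrm{WO}}$ to choose the bijections. This gives $|T|=|(\mathbb R\times\kappa)\sqcup\lambda|$ for some $\kappa,\lambda$. The assertion about $\omega_2$ was noted in (T2). ∎

## 8. Proof of Corollary B

Work in the theory of Theorem A.

**Part (b).** By (3), there is no Banach–Tarski paradox. As in Section 7, there is no Vitali set and no well-ordering of $\mathbb R$. In ZF, the Boolean prime ideal theorem implies the Hahn–Banach theorem, which implies the Banach–Tarski paradox by Pawlikowski's theorem [10]. So both fail.

**The order of the cardinals.** Write $C(\kappa,\lambda)=(\mathbb R\times\kappa)\sqcup\lambda$. The set $\mathbb R$ absorbs a factor $\omega_1$, and $\mathbb R\times\kappa$ absorbs a summand $\kappa$. So every set is equipotent with some $C(\kappa,\lambda)$, where $\kappa\le\lambda$ are well-ordered cardinals and either $\kappa=0$ or $\kappa\ge\aleph_1$. Consider only such pairs.

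We claim that if $C(\kappa',\lambda')$ maps onto $C(\kappa,\lambda)$, then $\kappa\le\kappa'$ and $\lambda\le\lambda'$. This is clear if $\kappa'=0$, so suppose $\kappa'\ge\aleph_1$. By (1) and (2), every well-orderable image of a set of reals has size at most $\aleph_1$. Hence
$$\lambda\le\aleph_1\cdot\kappa'+\lambda'=\lambda'.$$
No copy of $\mathbb R$ in the target is covered by the image of $\lambda'$. So each copy meets the image of $\mathbb R\times\kappa'$, and therefore $\kappa\le\aleph_1\cdot\kappa'=\kappa'$.

Conversely, the two inequalities give an inclusion $C(\kappa,\lambda)\subseteq C(\kappa',\lambda')$. This proves PP. It also shows that the cardinals are order-isomorphic to these pairs, ordered coordinatewise.

**Part (c).** In any nonempty class of pairs, the lexicographically least one is minimal. If an antichain is listed by increasing first coordinate, then its second coordinates decrease. So it is finite.

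**Sums.** Partition $I$ into a well-ordered family of pieces on which $|A_i|$ is constant, each piece being a singleton or equipotent with $\mathbb R$. By $\mathsf{AC}_{\mathrm{WO}}$, it suffices to treat each piece separately. So assume $|I|=|\mathbb R|$ and $|A_i|=|C(\kappa,\lambda)|\ne0$ for all $i$. Put $S=\bigsqcup_iA_i$ and $\lambda^*=\max(\lambda,\aleph_1)$.

A well-orderable subset of $S$ meets at most $\aleph_1$ of the sets $A_i$, so it has size at most $\lambda^*$.

On the other hand, $S$ maps onto $\mathbb R\times\lambda^*$. If $\lambda^*=\aleph_1$, use the projection onto $I$. Otherwise embed $S$ in $\mathbb R\times\mathrm{Ord}$. The projection of each $A_i$ to the ordinals has order type at least $\lambda$, and this gives surjections $A_i\to\lambda$ uniformly in $i$.

Thus $|S|=|C(\lambda^*,\lambda^*)|$. The same computation applies to the sets $B_i$, which completes (a). ∎
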